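# Robust Interference Alignment Is Polynomially Equivalent to Linear Beamforming

Claude

*Autonomous unpublished manuscript*

**Abstract.** Interference alignment offers each user of a Gaussian interference network half of its interference-free degrees of freedom (DoF). In large fully connected networks, the known schemes need either exponential channel diversity or exact knowledge of the gains. We study whether arbitrary codes can avoid both requirements. The transmitters know every channel matrix, except for one real factor on each cross link. This factor is constant in time and lies in an arbitrarily short interval. We prove that in every network the optimal DoF per user and antenna satisfy $d_{\rm lin}\le d\le c\,d_{\rm lin}^{1/25}$. Here $d_{\rm lin}$ is achieved by linear precoding with interference treated as noise, and $c$ is an absolute constant. As a consequence, a random fully connected network with $K$ users and $L$ subchannels retains a constant DoF per user if and only if $\log L=\Omega(K^2)$, even with successive sharing of decoded messages. We also characterize the generic static multi-antenna networks in which such codes achieve half of the DoF.

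## I. Introduction

There are two classical ways to give each of $K$ interfering users half of its DoF. Cadambe and Jafar [2] precode linearly over a number of channel states that is exponential in $K^2$. Motahari et al. [3] use a single state, but tune their constellations to the exact values of the gains. Ntranos, Maddah-Ali and Caire [1] avoid both costs in a cellular uplink, by exploiting local connectivity and passing decoded messages between receivers. They also argue that a useful scheme should scale with the network and should not depend on the strength of the interfering links.

The main evidence that these costs cannot be avoided in general concerns linear schemes. Without symbol extensions, the linear DoF per user vanish as $K$ grows [4], [5]. With diversity $L$ and $K\ge4$, they fall short of $1/2$ by at least a constant times $L^{-1/2}$ [6]. These results leave room for a nonlinear code that is both scalable and robust.

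The known converses for arbitrary codes do not exclude such a code. Uncertainty among finitely many generic states costs no DoF [7]. Aligned image set bounds [8] need the whole time sequence of gains to have a bounded density, so they do not apply to constant gains. The index coding bound [9] assumes that the transmitters know only the topology.

We call a code *robust* if it tolerates a slight weakening of each interfering link, and we prove three results about robust codes.

- *Arbitrary networks.* Robust codes are at most polynomially better than linear beamforming, uniformly over topologies, channel matrices, antennas and diversity (Theorem 1).
- *Fully connected networks.* A constant DoF per user is robustly achievable exactly when the diversity is exponential in $K^2$ (Theorems 2 and 3).
- *Cellular networks.* For generic static channels, half of the DoF is robustly achievable exactly when zero-forcing over two slots achieves it (Theorem 4).

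The main step replaces each codebook by a Gaussian vector that is approximately a short sum of dependent, rescaled codewords. Several of the tools are borrowed. Sumset arguments were brought to interference channels in [10], and we use their differential entropy forms [11]. Our choice of covariance resembles Forster's isotropic position [12]. The short sum is built with Maurey's empirical method and with Ornstein–Uhlenbeck damping, as in Pisier's work [13]. Theorem 1 is similar in spirit to the polynomial Freiman–Ruzsa theorem [14], and sums of dependent Gaussian vectors also appear in [15]. Neither of these two results is used.

Section II gives the model. Sections III, IV and V treat arbitrary, fully connected and cellular networks, and Section VI concludes. The longer proofs are in the appendices.

## II. Problem Formulation

### A. Network Model

There are $K\ge2$ transmit-receive pairs, $M$ antennas at each node and $L$ parallel subchannels. In each slot, receiver $i$ observes
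$$
y_i=H_{ii}x_i+\sum_{j\ne i}\alpha_{ij}H_{ij}x_j+z_i .
$$
Each $H_{ij}$ is block diagonal, with $L$ complex $M\times M$ blocks $H_{ij}^1,\dots,H_{ij}^L$ and operator norm at most one. These matrices are constant and known to all nodes. They may be singular or zero. The *strengths* $\alpha_{ij}\in[1-\gamma,1]$, where $0<\gamma\le1$, are constant and known only to the receivers.

A block of $m$ slots has $n=2MLm$ real dimensions. We write $X_j,Y_i\in\mathbb R^n$ for the signals in a block, and keep the symbol $H_{ij}$ for the induced real matrix. The noise is $\mathcal N(0,I_n)$, and $\mathbb E\|X_j\|^2\le nP$ with $P\ge2$. Rates are in nats per real dimension. The letter $c$ denotes positive absolute constants.

### B. Network Interference Cancellation

In the architecture of [1], the receivers decode in some order and pass their messages on to later receivers. We model this by setting $H_{ij}=0$ whenever receiver $i$ is given message $j$. Results for arbitrary matrices therefore cover this architecture.

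### C. Problem Statement

**Definition 1 (Robust code).** A rate tuple is *robustly achievable* if there are encoders that do not depend on $\alpha$, and decoders that may, whose error probability tends to zero uniformly in $\alpha$. The supremum of the average rate $\frac1K\sum_iR_i$ is denoted by $C_\gamma(P)$. ◊

**Definition 2 (Linear scheme).** A *linear scheme* consists of a number of slots $m$ and matrices $Q_j\succeq0$ with $\operatorname{tr}Q_j\le nP$. Its rates are
$$
\rho_i=\frac1{2n}\log\frac{\det(\Sigma_i+H_{ii}Q_iH_{ii}^T)}{\det\Sigma_i},\qquad
\Sigma_i=I+\sum_{j\ne i}H_{ij}Q_jH_{ij}^T .
$$
The supremum of $\frac1K\sum_i\rho_i$ is denoted by $C_{\rm lin}(P)$. ◊

Our goal is to compare the DoF per user, antenna and subchannel,
$$
d_\gamma=\limsup_{P\to\infty}\frac{C_\gamma(P)}{\frac12\log P},\qquad
d_{\rm lin}=\limsup_{P\to\infty}\frac{C_{\rm lin}(P)}{\frac12\log P}.
$$

In [1], robustness is formalized with $\alpha_{ij}\in\{0,1\}$, whereas we use an interval. Any scheme that works for all strengths in $[0,1]$ is robust in our sense.

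## III. Arbitrary Networks

**Theorem 1.** For every network, every $P\ge2$ and $\gamma\in(0,1]$, and every $\varepsilon\le1/4$ with $1/\varepsilon$ an integer,
$$
C_{\rm lin}(P)\le C_\gamma(P)\le2\varepsilon^{-24}C_{\rm lin}(4P/\varepsilon)+c\,\varepsilon\log(KP)+\log^+(\varepsilon^3/\gamma). \tag{1}
$$
In particular,
$$
d_{\rm lin}\le d_\gamma\le c\,d_{\rm lin}^{1/25}. \tag{2}
$$

To obtain (2), let $P\to\infty$ in (1) and take $1/\varepsilon=\max\{4,\lceil d_{\rm lin}^{-1/25}\rceil\}$. If $d_{\rm lin}=0$, let $\varepsilon\to0$.

**Remark 1.** By (1), the bound (2) still holds if the uncertainty shrinks as $\gamma=P^{-o(1)}$. It is false for $\gamma=0$, since real alignment [3] then gives $1/2$ in networks whose linear DoF tend to zero.

### A. Achievability

Let user $j$ precode a Gaussian codebook with $Q_j^{1/2}$, and let each receiver treat interference as noise. For all strengths, the covariance of interference plus noise is at most $\Sigma_i$. Hence the rates $\rho_i$ are robustly achievable.

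### B. Converse

All random vectors below have finite second moments. We call a vector *smooth* if it has an independent nondegenerate Gaussian summand. For two random vectors, taken to be independent, define
$$
\delta(X,N)=I(X;X+N).
$$
For smooth $N$ this equals $h(X+N)-h(N)$. When it is small, we say informally that $N$ *absorbs* $X$. If $N$ is independent of $(X,\Xi)$, we write $\delta(X,N\mid\Xi)=I(X;X+N\mid\Xi)$, which is at most $\delta(X,N)$.

**Lemma 1.** The following rules hold.

(a) $\delta(HX,HN+N')\le\delta(X,N)$ for every matrix $H$ and every $N'$ independent of $N$.

(b) If $N_1,\dots,N_k$ are independent and $X_1,\dots,X_k$ have any joint law, then $\delta(\sum X_l,\sum N_l)\le\sum\delta(X_l,N_l)$.

(c) If $X$ and $B$ are independent, then
$$
\delta(X,N)\le\delta(X+B,N)=\delta(X,B+N)+\delta(B,N).
$$
The right side is at most $\delta(X,N)+\delta(B,N)$, and also at most $\delta(X,B)+\delta(B,N)$.

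(d) If $B$ and $N$ are smooth, then $\delta(-X,N)\le\delta(X,B)+\delta(B,N)$.

(e) If $G\sim\mathcal N(0,\Sigma)$ in $\mathbb R^n$ and $\mathbb EXX^T\preceq a\Sigma$, then $\delta(X,G)\le\frac n2\log(1+a)$.

*Proof.* Rule (a) is data processing. For (b), bound the left side by $I\big((X_l)_l;(X_l+N_l)_l\big)$, the information carried by a memoryless channel. Rule (c) follows from the chain rule, applied in both orders, and from (a). For (d), take $X,B,N$ independent. Then
$$
h(X+B)+h(N+B)\ge h(N-X,\,X+B)\ge h(N-X)+h(B).
$$
Rule (e) is the capacity bound for Gaussian noise. ∎

The converse has two parts. First, a receiver sees only $O(n\log(KP))$ nats in total, so a randomly chosen interferer is absorbed by the others. Since its strength is unknown, small multiples of it are absorbed too. Second, whatever absorbs small multiples of a codebook also absorbs a Gaussian vector that is large enough to replace that codebook.

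We now state the second part. Fix $\varepsilon$ as in Theorem 1 and a positive integer $\ell$, and put
$$
w=\lceil\varepsilon\ell\rceil,\qquad k=\varepsilon^{-6},\qquad\kappa=2\varepsilon^{7/2}.
$$

**Definition 3 (Balanced covariance).** Let $Q\succ0$, and let $G\sim\mathcal N(0,Q)$ be independent of $X$. Let $\Gamma_v$ be the covariance of $X-\mathbb E[X\mid X+2^{v/2}G]$. We call $Q$ *balanced* for $X$ if
$$
\frac1w\sum_{v=0}^{w-1}2^{-v}\Gamma_v=\varepsilon Q. \tag{3}
$$
◊

If $X$ consists of independent blocks, each with a balanced covariance, then the direct sum of these covariances is balanced for $X$.

**Lemma 2.** Let $X\in\mathbb R^n$ satisfy $\mathbb E\|X\|^2\le nP_1$ and have an independent summand $\mathcal N(0,\nu I)$, where $P_1/(\varepsilon\nu)\le2^\ell$. Then $X$ has a balanced covariance $Q$ with
$$
\operatorname{tr}Q\le nP_1/\varepsilon,\qquad\delta(X,G)\le2\varepsilon n\ell .
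$$

**Lemma 3.** Let $Q$ be balanced for $X\in\mathbb R^{n'}$, and let $H$ be an $n\times n'$ matrix. Let $Z_0\sim\mathcal N(0,I_n/2)$ and smooth vectors $N_1,\dots,N_k$ be independent. For $0<u_0\le1$, let $b$ be uniform on $\{u_0\kappa2^{-(r+1)/2}:1\le r\le2\ell\}$. Then
$$
\delta\Big(HG,\,Z_0+\sum_lN_l\Big)\le12\varepsilon n\ell+n\log\frac1{u_0}+2^{-\ell}\operatorname{tr}(HQH^T)+\frac8{\varepsilon^2}\sum_l\mathbb E_b\,\delta(bHX,N_l).
$$

The covariance $Q$ depends on the codebook and not on the receiver, so one Gaussian replacement serves all receivers at once. The two lemmas are proved in Appendix A, and Theorem 1 is deduced in Appendix B.

## IV. Fully Connected Networks

In this section the blocks $H_{ij}^l$ are independent copies of a random $M\times M$ matrix $\mathbf H$. We assume that $\|\mathbf H\|\le1$, that $U\mathbf H$ has the law of $\mathbf H$ for every unitary $U$, and that $\mathbb E\,\mathbf H^*\mathbf H\succeq pI$ for some $p>0$. Rayleigh fading, conditioned on bounded norm and rescaled, is an example.

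**Theorem 2.** If $\mathbf H$ has a density, then almost surely, and without any backhaul,
$$
d_{\rm lin}\ge c\min\Big\{1,\frac{\sqrt{\log L}}{MK}\Big\}.
$$

**Theorem 3.** Let
$$
\theta=\Big(\frac{M\sqrt K+\sqrt{\log L}}{pK}\Big)^{1/50}.
$$
With probability at least $1-e^{-K}$, the following holds for all $P$, all $\gamma$ and all decoding orders, even if every receiver is given all earlier messages:
$$
C_\gamma(P)\le c\,\theta\log(KP)+\log^+(\theta^3/\gamma).
$$
In particular, $d_\gamma\le c\,\theta$.

Fix $\gamma$ and a law with a density, and let $K\to\infty$. The two theorems show that $d_\gamma$ stays bounded away from zero, with high probability, if and only if $\log L=\Omega(K^2)$.

The loss is also present at fixed SNR. For $L\le e^K$, the robust sum capacity is $O(K^{0.99}\log K)$. Thus successive message passing alone does not give the scalability obtained in [1]. Local connectivity is essential there.

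### A. Achievability

Theorem 2 is the scheme of [2], applied to $K'$ of the users. Treat their antennas as $MK'$ single-antenna pairs, with $e\le(MK')^2$ cross gains per subchannel. There are $D=\binom{2e}e\le4^e$ monomials of degree at most $e$ in these gains, and at most $2D$ monomials of degree at most $e+1$.

On a group of $3D$ subchannels, let every antenna use the $D$ monomials as beamforming vectors. At each receive antenna, the interference lies in the span of the monomials of degree at most $e+1$. The desired vectors are $D$ further monomials, since they contain the direct gain. Any $3D$ or fewer distinct monomials, evaluated at $3D$ independent points with a density, are almost surely linearly independent. Zero-forcing therefore gives $1/3$ DoF per active antenna on this group.

If $L\ge3\cdot4^{(MK')^2}$, such groups cover at least half of the subchannels, so $d_{\rm lin}\ge K'/(6K)$. Take the largest admissible $K'\le K$. If there is none, serve one user. ∎

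### B. Converse

We need a bound on linear schemes that allows unlimited symbol extensions, power control and message passing. It is proved in Appendix C.

**Lemma 4.** With probability at least $1-e^{-K}$, we have $C_{\rm lin}(P)\le c\,\theta^{25}\log(KP)$ for all $P\ge2$ and all decoding orders.

Theorem 3 is trivial if $\theta\ge1$. Otherwise take $1/\varepsilon=\max\{4,\lceil1/\theta\rceil\}$, so that $\theta/4\le\varepsilon\le\theta$. Since $\theta\ge K^{-1/100}$, we have $\log(4KP/\varepsilon)\le c\log(KP)$. Substituting Lemma 4 into (1) proves the theorem. ∎

## V. Cellular Networks

At the value $1/2$, the comparison with linear schemes can be made exact. Let $L=1$ and $M\ge2$, and fix any set of interfering links. Form the bipartite graph with vertices $\mathsf t_1,\dots,\mathsf t_K,\mathsf r_1,\dots,\mathsf r_K$, in which $\mathsf t_j$ is joined to $\mathsf r_i$ when $j\ne i$ interferes at receiver $i$. Call a component *rigid* if it has more edges than vertices.

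**Theorem 4.** For almost all matrices on the direct and interfering links, the following are equivalent.

(i) For some $\gamma>0$, robust codes give every user $1/2$ DoF per antenna.

(ii) No user $i$ has $\mathsf t_i$ and $\mathsf r_i$ in the same rigid component.

(iii) Zero-forcing over two slots gives every user $1/2$ DoF per antenna.

In the hexagonal network of [1], an interior sector belongs to two triangles of mutually interfering sectors. Without message passing, these five sectors produce a connected bipartite graph with 10 vertices and 12 edges, which violates (ii). Hence no robust code gives every sector $M/2$ DoF in that network without a backhaul.

### A. Achievability

Clearly (iii) implies (i). Assume (ii), and choose a basis $f_{x,1},\dots,f_{x,M}$ of $\mathbb C^M$ at every vertex $x$, as follows. In a rigid component the choice is arbitrary. Any other component has at most one cycle. Start from an eigenbasis of the channel map around that cycle, or from any basis if there is no cycle, and propagate it along a spanning tree. Then $H_{ij}f_{\mathsf t_j,a}$ is a multiple of $f_{\mathsf r_i,a}$ on every edge of the component.

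Assign to each component $\mathcal C$ vectors $g_{\mathcal C,1},\dots,g_{\mathcal C,M}\in\mathbb C^2$. All these vectors are pairwise nonparallel, except that the $M$ vectors of a rigid component are equal. For $x\in\mathcal C$, put
$$
V_x=\operatorname{span}\{f_{x,a}\otimes g_{\mathcal C,a}:1\le a\le M\}.
$$
User $j$ transmits in $V_{\mathsf t_j}$, so all interference at receiver $i$ lies in $V_{\mathsf r_i}$.

The condition $(H_{ii}\otimes I)V_{\mathsf t_i}\cap V_{\mathsf r_i}=0$ is the nonvanishing of a polynomial in $H_{ii}$. By (ii), it holds for the matrix that sends $f_{\mathsf t_i,a}$ to $f_{\mathsf r_i,a+1}$, with indices modulo $M$. It therefore holds for almost all $H_{ii}$, which proves (iii).

### B. Converse

Assume (i). As $P\to\infty$, Fano's inequality gives inputs with $I(X_i;Y_i)\ge(\frac14-o(1))n\log P$ for all $i$ and $\alpha$.

Write $X\lesssim X'$ if $\delta(X,X'+Z)=o(n\log P)$, where $Z$ is standard Gaussian. Replacing $Z$ by a Gaussian vector whose covariance lies between fixed positive multiples of $I$ changes $\delta$ by $O(n)$. By Lemma 1, the relation $\lesssim$ is therefore transitive, and it is preserved when a fixed $M\times M$ matrix is applied to both sides.

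Since $h(Y_i)\le\frac n2\log P+O(n)$, the interference plus noise at each receiver has entropy at most $(\frac14+o(1))n\log P$. The cross matrices are invertible, so one interferer at full strength, plus noise, already has entropy at least $(\frac14-o(1))n\log P$. Thus, for distinct interferers $j,j'$ at any receiver $i$,
$$
aH_{ij}X_j\lesssim H_{ij'}X_{j'}\qquad\text{for all }a\in[1-\gamma,1]. \tag{4}
$$

Now suppose that $\mathsf t_i$ and $\mathsf r_i$ lie in one rigid component, and let
$$
\mathcal A=\{A\in\mathbb C^{M\times M}:AX_i\lesssim X_i\}.
$$
Apply (4) along a walk from $\mathsf t_i$ to another transmitter and back. This gives $aI\in\mathcal A$ for all $a\in[1-\gamma,1]$. The set $\mathcal A$ is closed under products by transitivity, under sums by Lemma 1(b) and (c), and under negation by (d). It is therefore a real algebra.

By (4), $\mathcal A$ contains the channel map around each closed walk from $\mathsf t_i$. Two edges outside a spanning tree give a generic pair $A_1,A_2$ of such maps. The eigenvalues of $A_1$ and their conjugates are $2M$ distinct numbers. Hence real polynomials in $A_1$ give all complex matrices that are diagonal in its eigenbasis. In that basis $A_2$ has no zero entry, so $\mathcal A=\mathbb C^{M\times M}$.

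Let $j$ interfere at receiver $i$. A path from $\mathsf t_i$ to $\mathsf t_j$ gives an invertible $A$ with $AX_i\lesssim H_{ij}X_j$. Since $A^{-1}H_{ii}\in\mathcal A$,
$$
H_{ii}X_i\lesssim AX_i\lesssim H_{ij}X_j .
$$
At full strengths this forces $I(X_i;Y_i)=o(n\log P)$, a contradiction. ∎

## VI. Conclusions

Once a code must tolerate a slight change in the strength of its interfering links, its DoF are bounded by a fixed power of the linear DoF. Upper bounds on $d_{\rm lin}$ thus become information-theoretic converses. For fully connected networks, this shows that scalable alignment needs either diversity exponential in $K^2$ or link strengths known to a precision polynomial in the SNR.

We have not optimized the exponent $1/25$ and do not know its best value. The method gives no bound when the strengths are known exactly.

## Appendix A: Proofs of Lemmas 2 and 3

### A. Proof of Lemma 2

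Over $Q\succ0$, with $G\sim\mathcal N(0,Q)$, minimize
$$
F(Q)=\frac1w\sum_{v=0}^{w-1}\delta(X,2^{v/2}G)+\frac\varepsilon2\log\det Q .
$$
The Gaussian summand of $X$ gives $F(Q)\ge\frac12\sum_\mu[\log(1+\nu2^{-w}/\mu)+\varepsilon\log\mu]$, where $\mu$ runs over the eigenvalues of $Q$. Each term tends to infinity as $\mu\to0$ or $\mu\to\infty$, so a minimizer exists.

We use the matrix I-MMSE identity [16]. For independent noise $G'\sim\mathcal N(0,\Sigma)$ with $\Sigma\succ0$, it states that
$$
\nabla_\Sigma I(X;X+G')=-\tfrac12\Sigma^{-1}\Gamma\Sigma^{-1},
$$
where $\Gamma$ is the covariance of $X-\mathbb E[X\mid X+G']$. The equation $\nabla F=0$ is then exactly (3). Since $\Gamma_v\preceq\operatorname{Cov}X$, the trace bound follows.

Revealing everything but the Gaussian summand gives $\Gamma_v\succeq(\nu^{-1}I+2^{-v}Q^{-1})^{-1}$. By (3), every eigenvalue of $Q$ satisfies $\varepsilon\ge(1+2^w\mu/\nu)^{-1}$, and so $\mu\ge\nu2^{-w}$. Also,
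$$
F(Q)\le F\big((P_1/\varepsilon)I\big)\le\frac{\varepsilon n}2\big(1+\log(P_1/\varepsilon)\big).
$$
Together these give
$$
\frac1w\sum_v\delta(X,2^{v/2}G)\le\frac{\varepsilon n}2\big(1+(\ell+w)\log2\big).
$$
Finally, $h(X+G)\le h(X+2^{v/2}G)$ implies $\delta(X,G)\le\delta(X,2^{v/2}G)+\frac{nv}2\log2$. Since $v\le\varepsilon\ell$ and $w\le\ell$, we obtain $\delta(X,G)\le2\varepsilon n\ell$. ∎

### B. A Gaussian Vector as a Sum of Dependent Codewords

Let $Q$ be balanced for $X$. Let $\beta(\cdot)$ be an independent Brownian motion with covariance $Q$ per unit time, and set $U_v=X+\beta(2^{v+1})$ for $v\in\mathbb Z$.

**Lemma 5.** There is a joint law of $G\sim\mathcal N(0,Q)$ and triples $(v_l,U^l,X^l)$, $1\le l\le k$, with the following properties.

1. Each triple has the law of $(v,U_v,X)$, where $v$ is independent and uniform on $\{0,\dots,w-1\}$.
2. The collection $\Xi=(v_l,U^l)_{l\le k}$ is independent of $G$. The law of $X^l$ given $\Xi$ equals its law given $(v_l,U^l)$.
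3. $G=\kappa\sum_l2^{-(v_l+1)/2}(X^l-U^l)+E$, where $\mathbb E\,EE^T\preceq8\varepsilon Q$.

*Proof.* Draw $(v,U,X)$ with $U=U_v$, and write $\sigma=2^{(v+1)/2}$. Take an independent $G'\sim\mathcal N(0,Q)$ and put $U'=X+\sigma G'$. Given $v$, the pair $(U,U')$ has the sufficient statistic $(U+U')/2$, whose noise covariance is $2^vQ$. Thus $\hat X=\mathbb E[X\mid v,U,U']$ has error covariance $\Gamma_v$.

Let $X^*$ be a conditionally independent copy of $X$ given $(v,U,U')$, and put $V=(X^*-U)/\sigma$. The triple $(v,U,X^*)$ has the law of $(v,U,X)$, so $V\sim\mathcal N(0,Q)$. Both $U$ and $X$ are independent of $G'$. Given $v$, we therefore have
$$
\mathbb E\,VG'^T=\sigma^{-1}\mathbb E(\hat X-X)G'^T=\sigma^{-2}\mathbb E(\hat X-X)(U'-X)^T=\sigma^{-2}\Gamma_v .
$$
The last step uses the orthogonality of $\hat X-X$ to $U'-\hat X$. Averaging over $v$ and using (3) gives $\mathbb E\,VG'^T=\frac\varepsilon2Q$. Hence the Hermite expansion of $\mathbb E[V\mid G']$ has constant term zero and linear term $\frac\varepsilon2G'$.

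Let $\tau=\varepsilon^{3/2}$ and $G=\tau G'+\sqrt{1-\tau^2}\,G''$, with a fresh $G''\sim\mathcal N(0,Q)$. By Mehler's formula, conditioning on $G$ multiplies the Hermite component of degree $r$ by $\tau^r$. Applying this to each linear functional of $V$ gives
$$
\mathbb E[V\mid G]=\frac{\tau\varepsilon}2G+R,\qquad\mathbb E\,RR^T\preceq\tau^4Q=\varepsilon^6Q .
$$

Given $G$, draw the $k$ triples independently from the conditional law of $(v,U,X^*)$. Property 1 is immediate. The pair $(v,U)$ is independent of $G$, so $\Xi$ is too. The law of $X^l$ given $(\Xi,G)$ depends only on $(v_l,U^l,G)$, and integrating out $G$ proves Property 2.

Let $V_l$ be the corresponding copies of $V$. The deviations $V_l-\mathbb E[V\mid G]$ are uncorrelated with each other and with $R$. Therefore $\frac1k\sum_lV_l-\frac{\tau\varepsilon}2G$ has second moment at most $(\varepsilon^6+1/k)Q=2\varepsilon^6Q$. Multiplying this vector by $2/(\tau\varepsilon)=k\kappa$ proves Property 3. ∎

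### C. Proof of Lemma 3

Put $N=\sum_lN_l$, $\varphi(u)=h(Z_0+N+uHG)$ and $u_r=u_02^{-r/2}$. We must bound $\varphi(1)-\varphi(0)$. The capacity bound for Gaussian noise gives
$$
\varphi(1)-\varphi(u_0)\le n\log(1/u_0),\qquad
\varphi(u_\ell)-\varphi(0)\le2^{-\ell}\operatorname{tr}(HQH^T).
$$
It remains to treat the $\ell$ scales in between.

*One scale.* Fix $1\le r\le\ell$ and write $u=u_r$. Let $G_0,\dots,G_k$ be independent centered Gaussian vectors, with covariance $Q/2$ for $G_0$ and $Q/(2k)$ for the others. Then
$$
\varphi(u_{r-1})-\varphi(u_r)\le\delta\Big(uHG,\ uHG_0+\sum_{l\ge1}(N_l+uHG_l)\Big).
$$
Realize $G$ as in Lemma 5. Conditioning on $\Xi$ leaves the right side unchanged. Apply Lemma 1(b) to the decomposition in Property 3, conditionally on $\Xi$. The error $E$ contributes $\delta(uHE,uHG_0\mid\Xi)\le8\varepsilon n$, by (e). By Properties 1 and 2, the $l$th summand contributes
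$$
\frac1w\sum_{v=0}^{w-1}I(X;Y\mid U_v),
$$
where
$$
Y=bHX+N_l+uHG_l,\qquad b=b_{r+v}:=u_0\kappa2^{-(r+v+1)/2}.
$$

Let $q=\lceil\log_2k\rceil\le4/\varepsilon$. The Markov chain $Y-X-U_{v-q}-U_v$ gives
$$
I(X;Y\mid U_v)=I(X;Y\mid U_{v-q})+I(U_{v-q};Y\mid U_v).
$$
By (a) and (e), the first term is at most
$$
\delta\big(bH(X-U_{v-q}),\,uHG_l\big)\le\frac n2\cdot2k\kappa^22^{-q}\le\frac{4\varepsilon n}k .
$$
The second term is at most $\psi_{l,b}(v-q)-\psi_{l,b}(v)$, where
$$
\psi_{l,b}(v)=I(U_v;\,bHX+N_l).
$$
Consequently,
$$
\varphi(u_{r-1})-\varphi(u_r)\le12\varepsilon n+\frac1w\sum_l\sum_{v=0}^{w-1}\big[\psi_{l,b_{r+v}}(v-q)-\psi_{l,b_{r+v}}(v)\big].
$$

*Summing the scales.* The function $\psi_{l,b}$ is nonincreasing and takes values in $[0,\delta(bHX,N_l)]$. Sum the last display over $r$, and group the terms by the value of $r+v\in\{1,\dots,2\ell\}$. Within a group, $b$ is fixed and the values of $v$ are distinct. The brackets therefore telescope to at most $q\,\delta(bHX,N_l)$. The total is at most
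$$
12\varepsilon n\ell+\frac{2\ell q}w\sum_l\mathbb E_b\,\delta(bHX,N_l).
$$
Since $2\ell q/w\le8\varepsilon^{-2}$, the lemma follows. ∎

## Appendix B: Proof of Theorem 1

A linear scheme attains the interference-free capacity of any one user, so $C_\gamma(P)\le KC_{\rm lin}(P)$. This proves (1) when $K<\varepsilon^{-24}$. Otherwise, set
$$
s=\lfloor\varepsilon^{24}K\rfloor,\quad t=\Big\lfloor\frac K{4k}\Big\rfloor,\quad\nu=K^{-3},\quad\ell=\lceil4\log_2(KP)\rceil,\quad u_0=\min\{1,\gamma/\varepsilon^3\}.
$$
Then $K/s\le2\varepsilon^{-24}$ and $s/t\le8\varepsilon^{18}\le1$. Every value of $b$ in Lemma 3 is at most $u_0\varepsilon^{7/2}\le\gamma/2$.

Let $X_1,\dots,X_K$ be the codewords of a robust code. Put $\tilde X_j=X_j+D_j$ with independent $D_j\sim\mathcal N(0,\nu I)$. Lemma 2, with $P_1=2P$, gives balanced covariances $Q_j$ for the $\tilde X_j$. For independent $G_j\sim\mathcal N(0,Q_j)$, we have
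$$
\operatorname{tr}Q_j\le2nP/\varepsilon,\qquad\delta(X_j,G_j)\le\delta(\tilde X_j,G_j)\le2\varepsilon n\ell. \tag{5}
$$

### A. A Random Interferer Is Absorbed

Choose a receiver $i$ uniformly. Order the other users uniformly at random, and draw the $\alpha_{ij}$ independently and uniformly from $[1-\gamma,1]$. Entropies are computed with these choices fixed, and $\mathbb E$ averages over the choices.

Split off from the receiver noise independent parts $Z_0\sim\mathcal N(0,I/2)$ and $Z_j\sim\mathcal N(0,I/(2K))$ for $j\ne i$. Put $W_j=\alpha_{ij}H_{ij}X_j+Z_j$.

Let $f(r)$ be the expected entropy of the sum of the $W_j$ in any $r$ fixed positions of the ordering. If $B$ is such a sum and $j$ occupies another fixed position, then $\mathbb E\,\delta(W_j,B)=f(r+1)-f(r)$. These increments are nonincreasing by Lemma 1(a). Moreover,
$$
f(r+1)-f(1)\le\frac n2\log\big(2K(KP+1)\big)\le n\ell .
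$$
Hence
$$
\mathbb E\,\delta(\alpha_{ij}H_{ij}X_j,B)\le\mathbb E\,\delta(W_j,B)\le n\ell/r. \tag{6}
$$

Let $S'$ consist of the first $s-1$ users in the ordering, and let $A=\sum_{j\in S'}H_{ij}X_j$. Let $a$ be an independent random number in $[1-\gamma,1]$ with density at most $2/\gamma$. If $B$ is a sum over $r$ fixed positions outside $S'$, then (6) and Lemma 1(c) give
$$
\mathbb E\,\delta(aA,B)\le2sn\ell/r. \tag{7}
$$

### B. Small Multiples Are Absorbed

Divide the next $2kt\le K/2$ positions into $2k$ groups of size $t$. Denote the corresponding sums of the $W_j$ by $N_l'$ and $N_l''$, for $1\le l\le k$, and put $N_l=N_l'+N_l''$.

Fix $b\in(0,\gamma/2]$, and take $a$ uniform on $[1-\gamma,1-\gamma/2]$. Let $B$ be the sum of the first $r=\lceil\sqrt{st}\rceil\le t$ terms of $N_l'$. Since $bA=(a+b)A-aA$, Lemma 1(b) and (d) give
$$
\delta(bA,N_l)\le\delta\big((a+b)A,N_l'\big)+\delta(aA,B)+\delta(B,N_l'').
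$$
By (6), (7) and Lemma 1(c), the expectation of the right side is at most
$$
n\ell\Big(\frac{2s}t+\frac{2s}r+\frac rt\Big)\le6n\ell\sqrt{s/t}.
$$

Let $X=(\tilde X_j)_{j\in S'}$ and $G=(G_j)_{j\in S'}$, and let $H$ be the block row $[H_{ij}]_{j\in S'}$. Then $HX=A+\sum_{j\in S'}H_{ij}D_j$. By (c) and (e), the second part adds at most $nsK\nu\le n\ell\sqrt{s/t}$. Therefore
$$
\mathbb E\,\delta(bHX,N_l)\le7n\ell\sqrt{s/t}\le20\varepsilon^9n\ell .
$$

Apply Lemma 3, and write $N=Z_0+\sum_lN_l$. By (5), we have $2^{-\ell}\operatorname{tr}(HQH^T)\le\varepsilon n$. Hence
$$
\mathbb E\,\delta(HG,N)\le173\,\varepsilon n\ell+n\log(1/u_0). \tag{8}
$$

### C. Replacing the Codebooks

The output $Y_i$ is $H_{ii}X_i+N$ plus an independent vector. By Lemma 1(a) and two applications of (c),
$$
I(X_i;Y_i)\le\delta(H_{ii}X_i,N)\le\delta(X_i,G_i)+\delta(H_{ii}G_i,\,HG+Z_0)+\delta(HG,N).
$$

Consider the linear scheme in which the users in $S=S'\cup\{i\}$ have covariances $2Q_j$ and the others are silent. Its power is at most $4P/\varepsilon$, and the middle term above is exactly $n\rho_i$ for this scheme. The scheme depends only on $S$, and $i$ is uniform in $S$ given $S$. The middle term therefore has expectation at most $n(K/s)\,C_{\rm lin}(4P/\varepsilon)$. With (5) and (8), we obtain
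$$
\frac1{nK}\sum_i\mathbb E_\alpha I(X_i;Y_i)\le2\varepsilon^{-24}C_{\rm lin}(4P/\varepsilon)+175\,\varepsilon\ell+\log^+(\varepsilon^3/\gamma).
$$
Fano's inequality now gives (1). ∎

## Appendix C: Proof of Lemma 4

Fix a number of slots. For $n\times n$ matrices $F$, define $\Phi(F)=\mathbb E[H_{12}FH_{12}^T]$. For $F\succeq0$, we have $\Phi(F)\succeq0$ and $p\operatorname{tr}F\le\operatorname{tr}\Phi(F)\le\operatorname{tr}F$.

By unitary invariance, $\Phi(F)$ commutes with every channel matrix whose $L$ blocks are unitary. These span all channel matrices over $\mathbb R$. Hence $\Phi(F)$ commutes with every possible channel matrix and with its transpose.

### A. A Spectral Estimate

We claim that, for some $\lambda=c(M\sqrt K+\sqrt{\log L})\ge2$, the following holds with probability at least $1-e^{-K}$. For every number of slots and all matrices $F_j$,
$$
\sum_i\Big\|\sum_{j\ne i}\big(H_{ij}F_jH_{ij}^T-\Phi(F_j)\big)\Big\|_F^2\le\lambda^2\sum_j\|F_j\|_F^2. \tag{9}
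$$

Cut each $F_j$ into $2M\times2M$ blocks. The map in (9) acts separately on each block position, in a way that depends only on the two subchannel indices $(l,l')$. There it is a square matrix of size $4M^2K$. Its diagonal blocks vanish, and its off-diagonal blocks are the independent matrices $H_{ij}^l\otimes H_{ij}^{l'}$ in real form, minus their means.

For fixed unit vectors, Hoeffding's inequality shows that the associated bilinear form exceeds $x$ with probability at most $e^{-x^2/2}$. The operator norm is at most twice the maximum of this form over two $1/4$-nets, each of size at most $9^{4M^2K}$. A union bound over the nets and the $L^2$ pairs $(l,l')$ proves the claim.

### B. Truncating the Covariances

Assume (9). Assume also that $\lambda\le pK$, since otherwise the lemma is trivial. Fix a decoding order and a linear scheme. By continuity, we may take every $Q_j\succ0$.

Divide the order into $J=\lceil\sqrt{pK/\lambda}\rceil$ consecutive groups $S_1,\dots,S_J$ of size at most $2K/J$, with $S_1$ decoded last. A receiver in $S_g$ suffers interference from all of $S_1,\dots,S_{g-1}$.

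Starting from $T_0=I$, choose $T_g$ so that
$$
T_g=T_{g-1}+\sum_{j\in S_g}\Phi(Q_j'),\qquad Q_j'=(Q_j^{-1}+\lambda T_g^{-1})^{-1}\quad(j\in S_g).
$$
A solution exists by Brouwer's theorem, applied to the matrix interval from $T_{g-1}$ to $T_{g-1}+\sum_{j\in S_g}\Phi(Q_j)$. We have $Q_j'\preceq Q_j$ and $\operatorname{tr}T_g\le n(1+KP)$, and $T_g$ commutes with all channel matrices.

For $j\in S_1\cup\dots\cup S_g$, put $F_j^g=T_g^{-1/2}Q_j'T_g^{-1/2}$. Then
$$
F_j^g\preceq I/\lambda,\qquad T_g^{-1}+\sum_j\Phi(F_j^g)=I,\qquad\sum_j\operatorname{tr}F_j^g\le n/p. \tag{10}
$$

For $i\in S_g$, define
$$
\Sigma_i'=I+\sum_{j\in S_1\cup\dots\cup S_{g-1}}H_{ij}Q_j'H_{ij}^T\preceq\Sigma_i,\qquad
\Omega_i=T_{g-1}^{-1/2}\Sigma_i'T_{g-1}^{-1/2}.
$$
By (9) and (10), applied at level $g-1$,
$$
\sum_{i\in S_g}\|\Omega_i-I\|_F^2\le\lambda n/p. \tag{11}
$$

### C. Bounding the Rates

The function $\Delta(Q,\Sigma)=\log\det(\Sigma+Q)-\log\det\Sigma$ is nonincreasing in $\Sigma$. For $\Sigma''\succeq0$, it satisfies
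$$
\Delta(Q,\Sigma)\le\Delta(Q,\Sigma+\Sigma'')+\Delta(\Sigma'',\Sigma).
$$
Starting from $\Sigma_i'$, we use this inequality twice. First raise to $1/2$ all smaller eigenvalues of $\Omega_i$, which makes the noise covariance at least $T_{g-1}/2$. Then raise $T_{g-1}/2$ to $T_g/2$.

Put $\hat Q_i=T_g^{-1/2}Q_iT_g^{-1/2}$. Since $H_{ii}$ is a contraction that commutes with $T_g$, and $\lambda\ge2$, we obtain
$$
2n\rho_i\le\sum_{\mu<1/2}\log\frac1{2\mu}+\log\frac{\det T_g}{\det T_{g-1}}+\log\det(I+\lambda\hat Q_i), \tag{12}
$$
where $\mu$ runs over the eigenvalues of $\Omega_i$. Let $\Lambda=K^2P$. We sum the three terms over $i$.

- The first term has at most $4\|\Omega_i-I\|_F^2$ summands, each at most $\log\Lambda+1/(\Lambda\mu)$. Also, $\operatorname{tr}\Omega_i^{-1}\le\operatorname{tr}T_{g-1}\le n(1+KP)$. By (11), the total is at most $4(J\lambda n/p)\log\Lambda+2n$.

- The second term telescopes. Its total is at most $(2K/J)\,n\log(1+KP)$.

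- For the third term, use the inequality $\log(1+y)\le2(1+\log\Lambda)\frac y{1+y}+\frac y\Lambda$ for $y\ge0$, together with $\hat Q_i(I+\lambda\hat Q_i)^{-1}=F_i^g$ and $\operatorname{tr}\hat Q_i\le nP$. By (10), the total is at most $2(1+\log\Lambda)J\lambda n/p+n$.

Dividing the sum of (12) by $2nK$ gives
$$
\frac1K\sum_i\rho_i\le c\Big(\frac1J+\frac{J\lambda}{pK}\Big)\log(KP)\le c\sqrt{\frac\lambda{pK}}\,\log(KP)\le c\,\theta^{25}\log(KP).\qquad\blacksquare
$$
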